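\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title{Sharp decay for oscillatory integral operators with generic phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
The optimal power of $L^2$ decay is determined for oscillatory integral operators whose phase is a generic homogeneous polynomial, in every degree and every pair of dimensions. This settles a problem of Greenleaf, Pramanik, and Tang, who treated $2+2$ dimensions and phases of high degree. The optimal exponent for generic smooth phases in $n+n$ variables is also found when $n \geq 162$. Both results come from an induction on scales which is governed by the gaps in the spectrum of the mixed Hessian.
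\end{abstract}

This paper is concerned with the rate at which the $L^2$ norm of the operator
\begin{equation}
T_\lambda f(x) := \int_{\R^n} e^{i \lambda S(x,z)} a(x,z) f(z) \, dz, \qquad x \in \R^N, \label{operator}
\end{equation}
decays as $\lambda \to \infty$ (where $S$ is smooth and real, $a$ is smooth and compactly supported, and, after taking adjoints if necessary, $N \geq n$). Let $H := S_{xz}$ be the $N \times n$ mixed Hessian. By H\"ormander's theorem \cite{hormander}, $\|T_\lambda\| \leq C\lambda^{-(n-k)/2}$ when the rank of $H$ is everywhere at least $n-k$. For $k>0$ this is rarely the truth. When $N=n=1$, the correct rate for analytic phases was found by Phong and Stein \cite{ps94}, \cite{ps97}. In higher dimensions most sharp results concern corank one singularities such as folds and cusps; see the survey of Greenleaf and Seeger \cite{gs}. There has also been recent progress in $2+1$ dimensions, by Xu \cite{xu} and by Lang and Tang \cite{lt}.

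Greenleaf, Pramanik, and Tang \cite{gpt} took up the problem of finding the optimal rate when $S$ is a generic homogeneous polynomial of degree $m \geq 3$, so that $H$ vanishes completely at the origin. They obtained it when $m > N+n$, up to a logarithm when $m = N+n$, and for cubics in $2+2$ dimensions. They also treated phases for which $H$ has full rank away from the origin, but in general that condition is not generic. The range $3 \leq m < N+n$ was otherwise left open. Later work on the problem, such as that of He and Shi \cite{hs}, extends the high-degree result to $L^p$. The first theorem covers the whole range.

\begin{theorem}\label{homthm}
Let $N \geq n \geq 1$ and $m \geq 3$, and suppose $(N,n,m)$ is not $(1,1,3)$, $(2,1,3)$, or $(2,2,3)$. There is a dense open set $U$ of real forms of degree $m$ on $\R^{N+n}$ with the following property. If $P \in U$, if $S-P$ vanishes to order $m+1$ at the origin, and if $a$ is supported sufficiently near the origin, then for $\lambda \geq 2$
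\[
\|T_\lambda\| \leq C \begin{cases}
\lambda^{-\frac{N+n}{2m}} & \text{if } N+n < mn, \\
\lambda^{-\frac n2} (\log \lambda)^{\frac12} & \text{if } N+n = mn, \\
\lambda^{-\frac n2} & \text{if } N+n > mn.
\end{cases}
\]
When $S=P$, the support of $a$ may be any compact set. If $a(0) \neq 0$, the first and third bounds cannot be improved. Neither can the second, provided that $P_z(x,0)=0$ for some real $x \neq 0$, which holds on a nonempty open subset of $U$.
\end{theorem}

The three excluded cases are already in the literature. For generic $S=P$ the norm is $O(\lambda^{-1/3})$, $O(\lambda^{-1/2}\log\lambda)$, and $O(\lambda^{-2/3})$, by Phong and Stein \cite{ps94}, Tang \cite{tang}, and \cite[Theorem 1.4]{gpt} respectively. The generic power of $\lambda$ is therefore $\min\{\frac{N+n}{2m},\frac n2\}$ in every case.

The second result concerns phases with no homogeneity. A generic smooth phase in $n+n$ variables has corank at most $\kappa := \lfloor \sqrt{2n} \rfloor$, so H\"ormander's theorem loses $\kappa/2$ in the exponent. In high dimensions the true loss is one third of this.

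\begin{theorem}\label{smooththm}
Let $N = n \geq 162$, let $\Omega \subset \R^{2n}$ be a closed ball, and let $a \not\equiv 0$ be supported in its interior. For all $S$ in a dense open subset of $C^\infty(\Omega)$ and all $\epsilon>0$,
\[ \|T_\lambda\| \leq C_\epsilon \lambda^{-\frac n2 + \frac \kappa 6 + \epsilon}. \]
For all $S$ in some nonempty open subset of $C^\infty(\Omega)$, one has $\|T_\lambda\| \geq c\lambda^{-\frac n2 + \frac \kappa 6}$ for large $\lambda$.
\end{theorem}
No claim is made that the $\epsilon$ or the number $162$ is necessary.

Both theorems follow from a local estimate whose hypothesis involves only linear algebra. Write $p=(x,z)$ and $g := N-n$. A {\it frame of order $k \geq 1$} at $p$ is a pair of subspaces $X \subset \R^N$, $Z \subset \R^n$ such that
\[ \dim X = g+k, \qquad \dim Z = k, \qquad H(p)^T X = 0, \qquad H(p) Z = 0. \]
These subspaces need not be the full kernels. Define linear maps $R$ and $L$, from $X$ and $Z$ respectively into the bilinear forms on $X \times Z$, by
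\begin{equation}
R(h)(w,v) := \partial_h \partial_w \partial_v S(p), \qquad L(h')(w,v) := \partial_{h'} \partial_w \partial_v S(p). \label{RL}
\end{equation}
Here vectors in $X$ differentiate in $x$ and vectors in $Z$ differentiate in $z$. Set $e_R := \dim \ker R$ and $e_L := \dim \ker L$. The {\it index} of the frame is $k+e_L+e_R$. It will be shown that the loss in the exponent is at most $(E-g)_+/6+\epsilon$ when every frame has index at most $E$.

{\bf Examples.} Theorem \ref{homthm} gives the rate $\lambda^{-1}$ for generic cubics in $3+3$ and in $5+2$ dimensions. It also removes the logarithm from the bound in \cite{gpt} for quartics in $2+2$ dimensions. A two-sided fold has index $1$, which corresponds to the familiar loss of $\frac16$. The phase $z_1|x|^2 + x_1|z|^2$ shows why subspaces of the kernels must be allowed. The frame $(\R^n,\R^n)$ at the origin has index $n$, yet the decay is no better than $\lambda^{-1}$. This is detected by the frame $(\{x_1=0\},\{z_1=0\})$, whose index is $3(n-1)$.

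The method is an adaptation to operators of Gressman's treatment of scalar integrals with cubic nondegeneracy \cite{gressman}. Three of its ideas are used. First, cancellation is measured by nonisotropic balls built from the spectrum of the Hessian and truncated at the length $\lambda^{-1/3}$. Second, the argument proceeds through scales at which the spectrum has a gap, and only boundedly many scales have none. Third, genericity is established by counting the dimension of an incidence relation. The use of almost orthogonality after a decomposition by the size of the Hessian goes back to Phong and Stein \cite{ps94} and is standard for folds and cusps \cite{gs}. The dyadic summation about the origin is that of \cite{gpt}.

The new point is that two pieces of the operator with the same spectral gap can interact only along the kernels of $R$ and $L$. This is proved in section \ref{gapsec}. In section \ref{orthsec} it is combined with the Cotlar--Stein lemma, one scale at a time, to give the local estimate. Sections \ref{homsec} and \ref{smoothsec} contain the dimension counts and the proofs of the theorems.

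\section{Spectral gap geometry}
\label{gapsec}
Some conventions are needed first. In this section and the next, $\Omega$ is a compact set, and $a$ is supported in a fixed compact subset of its interior. After modifying $S$ outside $\Omega$, one may assume that all derivatives of $S$ are bounded. The notation $A \lesssim B$ means that $A$ is at most a constant times $B$. The constant may depend on $S$, on these sets, on bounds for finitely many derivatives of $a$, and on the parameters $\epsilon$ and $M$ appearing below. It never depends on $\lambda$ or on a length scale. All estimates remain uniform if $S$ depends smoothly on a parameter in a compact interval and the hypotheses hold uniformly in that parameter.

Let $s_1(p) \geq \cdots \geq s_n(p) \geq 0$ be the singular values of $H(p)$. These are Lipschitz functions of $p$. The maps \eqref{RL} make sense for any pair of subspaces, and the first proposition compares approximate frames with true ones.

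\begin{proposition}\label{stable}
There is a $c>0$ with the following property. Let $p \in \Omega$, let $\dim X = g+k$ and $\dim Z = k \geq 1$, and suppose that $\|H(p)^T|_X\|$ and $\|H(p)|_Z\|$ are at most $c$. Then there is a frame of order $k$, at some point of $\Omega$, whose numbers $e_R$ and $e_L$ are upper bounds for the number of singular values less than $c$ of the maps $R$ and $L$ attached to $(p,X,Z)$.
\end{proposition}
\begin{proof}
Otherwise there are counterexamples $(p_j,X_j,Z_j)$ with $c_j \to 0$. A subsequence has constant $k$ and converges to a frame. The nonzero singular values of the limiting maps $R$ and $L$ are bounded below, and singular values are continuous. So the limiting frame has the required property for large $j$, a contradiction. If $S$ depends on a parameter, that parameter is included in the compactness argument.
\end{proof}

The next proposition is the geometric core of the argument. In it, $C_1$ is any fixed constant.

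\begin{proposition}\label{gap}
Let $\theta$ be sufficiently small, $0<d\leq\theta$, and $t \geq d/\theta$. Suppose that at $p \in \Omega$ the last $k \geq 1$ singular values of $H$ are at most $C_1\theta d$ and the others are at least $t$. Then there are subspaces $V_R \subset \R^N$ and $V_L \subset \R^n$, depending only on $p$ and $k$, with these properties:
\begin{enumerate}
\item $k + \dim V_L + \dim V_R$ is at most the index of some frame of order $k$ in $\Omega$.
\item If $h \in \R^N$ satisfies
\[ |h| \lesssim d, \qquad |H(p)^T h| \lesssim \theta d t, \qquad s_{n-k+1}(p+(h,0)) \lesssim \theta d, \]
then $\dist(h,V_R) \lesssim \theta d$.
\item The same holds for $h \in \R^n$, with $H(p)$, $(0,h)$, and $V_L$ in place of $H(p)^T$, $(h,0)$, and $V_R$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $H = H(p)$. Let $X^\perp$ and $Z^\perp$ be the spans of the left and right singular vectors belonging to $s_1,\ldots,s_{n-k}$. Then $HZ^\perp = X^\perp$ and $HZ \subset X$, and the restrictions $H|_Z$ and $H^T|_X$ have norm at most $C_1\theta d$. Let $V_R \subset X$ and $V_L \subset Z$ be spanned by the singular vectors of $R$ and $L$ with singular values less than $c$. Property 1 follows from proposition \ref{stable}.

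For property 2, split $h = h_1+h_2 \in X^\perp \oplus X$. Since $t|h_1| \leq |H^Th|$, one has $|h_1| \lesssim \theta d$. Let $H' := H(p+(h,0))$, so that $\|H'-H\| \lesssim d$. By hypothesis there is a $k$-dimensional subspace $Y \subset \R^n$ on which $|H'v| \lesssim \theta d|v|$. If $v = v_1+v_2 \in Z^\perp \oplus Z$ belongs to $Y$, then
\[ \theta^{-1}d\,|v_1| \leq |Hv| \lesssim d|v|, \]
so $|v_1| \lesssim \theta|v|$. Hence $v \mapsto v_2$ maps $Y$ onto $Z$, with $|v| \lesssim |v_2|$.

For $w \in X$ one has $w \cdot Hv_1 = 0$, and therefore
\[ |w \cdot H'v_2| = |w \cdot H'v - w \cdot (H'-H)v_1| \lesssim \theta d\,|w||v_2|. \]
On the other hand, Taylor's formula gives
\[ w \cdot H'v_2 = w \cdot Hv_2 + R(h_2)(w,v_2) + O\big((|h_1|+d^2)|w||v_2|\big). \]
Since $d^2 \leq \theta d$, it follows that $\|R(h_2)\| \lesssim \theta d$. Thus $\dist(h_2,V_R) \lesssim \theta d$.

For property 3, split $h = h_1+h_2 \in Z^\perp \oplus Z$. Again $|h_1| \lesssim \theta d$. The same computation with $H' := H(p+(0,h))$ gives $\|L(h_2)\| \lesssim \theta d$.
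\end{proof}

\section{Almost-orthogonality construction}
\label{orthsec}
One more definition is needed to state the local estimate. The phase will be said to have {\it finite type} on $\Omega$ if there is an $\eta \in (0,\frac12]$ such that, for all $z$, $\zeta$, and $0<\beta<1$, the set
\begin{equation}
\{ x : (x,z) \in \Omega,\ |S_z(x,z)-\zeta| \leq \beta,\ s_n(x,z) \leq \beta \} \label{finitetype}
\end{equation}
is covered by boundedly many balls of radius $\beta^\eta$, and if the same holds with the roles of $x$ and $z$ exchanged.

\begin{proposition}\label{main}
Suppose that every frame in $\Omega$ has index at most $E \geq 1$. Then for every $\epsilon>0$,
\begin{equation}
\|T_\lambda\| \lesssim \begin{cases} \lambda^{-\frac n2} & \text{if } E<g, \\ \lambda^{-\frac n2 + \frac{E-g}{6} + \epsilon} & \text{if } E \geq g. \end{cases} \label{local}
\end{equation}
Suppose in addition that $n \geq 2$, that $E \geq 2$, that $S$ has finite type on $\Omega$, and that every frame of order at least $2$ has index at most $E-1$. Then \eqref{local} holds with $E$ replaced by some real number $E'<E$.
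\end{proposition}

The rest of this section is the proof. One may take $\lambda$ large. Exponents denoted by $C$ depend only on $N$, $n$, and $E$.

Let $\sigma_0$ be the dyadic number in $[\lambda^{-1/3},2\lambda^{-1/3})$, and let $C_0$ be a large constant depending on $S$. Because $s_n$ is Lipschitz, for each dyadic $\sigma \in [\sigma_0,1]$ there is a function $\phi_\sigma$ which equals one where $s_n \leq C_0\sigma$, is supported where $s_n \leq 2C_0\sigma$, and satisfies $|\partial^\alpha\phi_\sigma| \lesssim \sigma^{-|\alpha|}$. For large $C_0$, $\phi_1=1$. Write $T_\lambda = \sum_\sigma T^\sigma$, where $T^\sigma$ has amplitude $a(\phi_\sigma-\phi_{\sigma/2})$ if $\sigma>\sigma_0$ and $a\phi_{\sigma_0}$ if $\sigma=\sigma_0$.

Fix $\sigma$. The dyadic cubes $q \subset \R^{N+n}$ of side $\sigma$ will be called {\it fine}. A smooth partition of unity gives $T^\sigma = \sum_q T_q$, where the amplitude $a_q$ is supported in the double of $q$ and $|\partial^\alpha a_q| \lesssim \sigma^{-|\alpha|}$. Discard the cubes with $a_q=0$, and choose a point $p_q \in \supp a_q$ for each of the others. For a family $\A$ of fine cubes, let $T_\A := \sum_{q \in \A}T_q$. To a cube $Q$ of side $d$ with a chosen point $p_Q$, attach the weight
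\[ W(Q) := d^{\,g} \prod_{i=1}^n \big(s_i(p_Q)+d\big)^{-1}. \]
Moving $p_Q$ by $O(d)$ changes $W(Q)$ by a bounded factor.

Fix a small $\epsilon>0$, and let $\theta$ be the dyadic number in $(\sigma^\epsilon/2,\sigma^\epsilon]$. Two fine cubes $q,q'$ are {\it right-linked} if there are points $(x,z) \in \supp a_q$ and $(x',z) \in \supp a_{q'}$ with
\begin{equation}
|S_z(x,z)-S_z(x',z)| \leq \theta^{-1}\sigma\,(|x-x'|+\sigma). \label{link}
\end{equation}
{\it Left-linked} cubes are defined by exchanging the roles of $x$ and $z$.

\begin{proposition}\label{cube}
For each fine cube, $\|T_q\|^2 \lesssim \lambda^{-n}W(q)$. For every $M$, one has $\|T_qT_{q'}^*\| \lesssim \lambda^{-M}$ unless $q$ and $q'$ are right-linked, and $\|T_q^*T_{q'}\| \lesssim \lambda^{-M}$ unless they are left-linked.
\end{proposition}
\begin{proof}
The usual integration by parts gives the following. Suppose that $b$ has bounded derivatives and support of bounded diameter, and that on this support $|\nabla\varphi| \geq \Lambda$ and $|\partial^\alpha\varphi| \lesssim 1+\Lambda$ for $|\alpha| \geq 2$. Then $|\int e^{i\varphi}b| \lesssim (1+\Lambda)^{-M}$.

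The kernel of $T_q^*T_q$ at $(z,z+h)$ vanishes unless $|h| \lesssim \sigma$. It is an integral in $x$ with phase $\lambda(S(x,z+h)-S(x,z))$. After $x$ is rescaled by $\sigma$, this phase has gradient $\lambda\sigma H(p_q)h + O(\lambda\sigma^2|h|)$, and its higher derivatives are $O(\lambda\sigma^2|h|)$. If $\sigma>\sigma_0$, then $|H(p_q)h| \geq \frac12C_0\sigma|h|$, so the first term dominates. If $\sigma=\sigma_0$, then $\lambda\sigma^2|h| \lesssim 1$. In either case the kernel is $O(\sigma^N(1+\lambda\sigma|H(p_q)h|)^{-M})$, and Schur's test gives
\[ \|T_q\|^2 \lesssim \sigma^N \prod_{i=1}^n \min\{\sigma,(\lambda\sigma s_i(p_q))^{-1}\}. \]
The product is the volume of the nonisotropic ball of displacements $h$ for which no cancellation occurs. Each factor is $O((\lambda\sigma(s_i+\sigma))^{-1})$. This is clear if $s_i \geq \sigma$, and otherwise $\sigma=\sigma_0$, so that $\lambda\sigma^3$ is comparable to one. The first claim follows.

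If $q$ and $q'$ are not right-linked, rescale $z$ by $\sigma$ in the kernel of $T_qT_{q'}^*$ at $(x,x')$. The phase then has gradient at least
\[ \Lambda := \lambda\theta^{-1}\sigma^2(|x-x'|+\sigma) \geq \lambda\sigma^{3-\epsilon} \geq \lambda^{\epsilon/3}, \]
and its higher derivatives are $O(\lambda\sigma^2|x-x'|) = O(\Lambda)$. So the kernel is $O(\lambda^{-M})$ for every $M$. The other product is handled in the same way.
\end{proof}

If $\sigma$ is bounded below in terms of $\epsilon$, there are boundedly many fine cubes, and $\|T^\sigma\| \lesssim \lambda^{-n/2}$. From here on, then, $\sigma$ and $\theta$ may be assumed small.

The Cotlar--Stein lemma \cite[Chapter VII]{stein} states that
\[ \Big\|\sum_\alpha U_\alpha\Big\|^2 \leq \Big(\sup_\alpha\sum_\beta\|U_\alpha^*U_\beta\|^{\frac12}\Big)\Big(\sup_\alpha\sum_\beta\|U_\alpha U_\beta^*\|^{\frac12}\Big). \]
Call two families of fine cubes left- or right-linked if some pair of their members is. Suppose that $\A$ is the disjoint union of families $\A_\alpha$, each left-linked to at most $M_L$ of these families and right-linked to at most $M_R$. There are only $O(\lambda^{(N+n)/3})$ fine cubes, so proposition \ref{cube} implies
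\begin{equation}
\|T_\A\|^2 \lesssim M_LM_R\Big(\max_\alpha\|T_{\A_\alpha}\|^2+\lambda^{-M}\Big). \label{cotlar}
\end{equation}
This inequality will now be applied at each scale between $\sigma$ and $1$.

\begin{proposition}\label{tree}
If every frame in $\Omega$ has index at most $E$, then every family $\A$ of fine cubes satisfies
\begin{equation}
\|T_\A\|^2 \lesssim \lambda^{-n}\sigma^{g-E}\theta^{-C}. \label{treebound}
\end{equation}
Suppose also that $n\geq2$, that frames of order at least $2$ have index at most $E-1$, and that $s_{n-1}(p_q) \leq t$ for all $q \in \A$, where $\sigma/\theta \leq t \leq 1$. Then the right-hand side may be multiplied by $t$.
\end{proposition}
\begin{proof}
Consider the dyadic cubes $Q$ which contain a member of $\A$ and have side $d = \sigma\theta^{-j} \leq \theta$ for some $j \geq 0$. Let $T_Q$ be the sum of the $T_q$ with $q \in \A$ and $q \subset Q$. Let $p_Q := p_q$ for one such $q$, and put $B(Q) := \|T_Q\|^2/W(Q)$. When $d>\sigma$, the cubes $Q' \subset Q$ of this kind with side $\theta d$ are the children of $Q$.

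Fix a large constant $C_1 \geq 2C_0$. A child $Q'$ is {\it gapped} if no singular value of $H(p_{Q'})$ lies in $(C_1\theta d,d/\theta)$. In that case let $k$ be the number of singular values which are at most $C_1\theta d$. Since $s_n(p_{Q'}) \leq 2C_0\sigma$, one has $k \geq 1$. Proposition \ref{gap} applies at $p_{Q'}$ with $d/\theta$ as the lower bound for the other singular values. Sort the gapped children into boundedly many classes according to $(k,\dim V_L,\dim V_R)$.

Suppose that $Q'$ and $Q''$ belong to the same class and are right-linked through the points $(x,z)$ and $(x+h,z)$. Then $|h| \lesssim d$. Since $\sigma/\theta \leq d$, the right-hand side of \eqref{link} is $O(d^2)$, and Taylor's formula gives $|H(p_{Q'})^Th| \lesssim d^2$. The point $p_{Q'}+(h,0)$ is within $O(\theta d)$ of $p_{Q''}$, so $s_{n-k+1} \lesssim \theta d$ there. By proposition \ref{gap}, $h$ is within $O(\theta d)$ of the space $V_R$ attached to $Q'$. For a given $Q'$, this leaves $O(\theta^{-\dim V_R})$ possibilities for $Q''$. In the same way there are $O(\theta^{-\dim V_L})$ left-linked children in the class. Moreover $W(Q') \lesssim \theta^{g-k}W(Q)$, because only the last $k$ factors of the product change by more than a constant.

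Apply \eqref{cotlar} to each class. For the ungapped children, use the triangle inequality and the bound $W(Q') \lesssim \theta^{-n}W(Q)$. It follows that some child $Q'$ satisfies
\begin{equation}
B(Q) \lesssim \lambda^{-M} + B(Q') \cdot \begin{cases} \theta^{\,g-(k+\dim V_L+\dim V_R)} & \text{if $Q'$ is gapped,} \\ \theta^{-C} & \text{otherwise.} \end{cases} \label{step}
\end{equation}
In the gapped case the factor is at most $\theta^{g-E}$.

Begin with a cube $Q_0$ of the largest allowed side $d_0 \in (\theta^2,\theta]$. Iterating \eqref{step} produces a chain $Q_0 \supset Q_1 \supset \cdots \supset Q_J$ with sides $d_j=\theta^jd_0$, which ends in a fine cube after $J \leq 1/\epsilon$ steps.

At most $2n$ members of this chain are ungapped. Indeed, suppose that $s_i(p_{Q_{j+1}}) > C_1\theta d_j$. All later chosen points are within $O(\theta d_j)$ of $p_{Q_{j+1}}$, so $s_i>\theta d_j$ at each of them if $C_1$ is large. For $l \geq j+2$ one has $\theta d_j \geq d_l/\theta$. Hence $s_i$ cannot be the reason that $Q_{l+1}$ is ungapped, and each index $i$ accounts for at most two steps.

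Since $B(Q_J) \lesssim \lambda^{-n}$ by proposition \ref{cube}, it follows that
\[ B(Q_0) \lesssim \lambda^{-n}(\sigma/d_0)^{g-E}\theta^{-C}. \]
The errors $\lambda^{-M}$ are absorbed by taking $M$ large, since the factors which multiply them are at most a fixed power of $\lambda$. There are $O(\theta^{-C})$ cubes $Q_0$, and $W(Q_0) \lesssim \theta^{-C}$. This proves \eqref{treebound}.

Under the additional hypotheses, every gapped child of a cube of side $d \geq t$ has $k \geq 2$. For such a step the factor in \eqref{step} is at most $\theta^{g-E+1}$. If $J_1$ members of the chain have side at least $t$, then $\theta^{J_1} \leq t/d_0 \leq t\theta^{-2}$. This supplies the extra factor $t$, after $C$ is increased.
\end{proof}

\begin{proof}[Proof of proposition \ref{main}]
By \eqref{treebound}, $\|T^\sigma\|^2 \lesssim \lambda^{-n}\sigma^{g-E-C\epsilon}$. Summing over dyadic $\sigma \in [\sigma_0,1]$ gives \eqref{local}, since $\epsilon$ is arbitrary.

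For the second assertion, let $t := \sigma^{\eta_1}$, where $\eta_1$ is small compared to $\eta$ and $\epsilon$ is small compared to $\eta_1$. The fine cubes with $s_{n-1}(p_q) \leq t$ are handled by the second part of proposition \ref{tree}. At each of the others, proposition \ref{gap} applies with $k=1$ for every $d$ in the range
\begin{equation}
\sigma\theta^{-2}t^{-1} \leq d \leq \theta t. \label{range}
\end{equation}
The spaces $V_L$ and $V_R$ do not depend on $d$. Sort these cubes by $l := \dim V_L$ and $r := \dim V_R$, and let $\A$ be one of the resulting classes. Then $l+r \leq E-1$.

Fix $q \in \A$, and let $F$ be the set of points $p_{q'}$ with $q' \in \A$ right-linked to $q$. On $F$ the coordinate $z$ varies by $O(\sigma)$, the vector $S_z$ varies by $O(\sigma/\theta)$, and $s_n \lesssim \sigma$. By finite type, $F$ is covered by boundedly many balls of radius $(\sigma/\theta)^\eta \leq \theta t$ centered in $F$.

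Now let $d$ satisfy \eqref{range}, let $p,p' \in F$ be within distance $d$, and let $h$ be the difference of their $x$-coordinates. Then
\[ |H(p)^Th| \lesssim \sigma\theta^{-1}+d^2 \lesssim \theta dt \quad \text{and} \quad s_n(p+(h,0)) \lesssim \sigma \leq \theta d. \]
By proposition \ref{gap}, the part of $F$ within distance $d$ of $p$ is covered by $O(\theta^{-r})$ balls of radius $\theta d$ centered in $F$. Repeat this, at most $1/\epsilon$ times, until the radius falls below the range \eqref{range}. Each of the final balls contains the chosen points of $O((\theta t)^{-C})$ fine cubes. Thus
\[ M_R \lesssim \sigma^{-(1-\eta)r}(\theta t)^{-C}, \quad \text{and likewise} \quad M_L \lesssim \sigma^{-(1-\eta)l}(\theta t)^{-C}. \]

On $\A$ one has $W(q) \lesssim \sigma^{g-1}t^{-C}$. Apply \eqref{cotlar} to the individual cubes, and note that $1+(1-\eta)(l+r) \leq E-\eta$ because $E \geq 2$. Together with the first group of cubes, this gives
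\[ \|T^\sigma\|^2 \lesssim \lambda^{-n}\sigma^{g-E}\big(t\theta^{-C}+\sigma^\eta(\theta t)^{-C}\big) \lesssim \lambda^{-n}\sigma^{g-E+\frac12\eta_1}. \]
Summing over $\sigma$ proves the claim with $E' = E-\frac12\eta_1$.
\end{proof}

\section{Proof of theorem 1}
\label{homsec}
The first task is to bound the indices of a generic form. Let $0 \leq e \leq \alpha$. For $\beta$ quadratic forms on $\R^\alpha$ to have a given $e$-dimensional subspace in their common kernel requires $\beta(e\alpha-\binom e2)$ independent linear conditions. Subtracting the dimension of the Grassmannian leaves
\[ c(e;\alpha,\beta) := \beta\Big(e\alpha-\binom e2\Big)-e(\alpha-e) = e\Big((\beta-1)\alpha+1-\frac{(\beta-2)(e-1)}2\Big). \]
In particular,
\begin{equation}
c(e;\alpha,1) = \frac{e(e+1)}2, \qquad c(e;\alpha,\beta) \geq \frac{e\beta(\alpha+1)}2 \ \text{ for } \beta \geq 2. \label{cbound}
\end{equation}

Put $D := g+k$. The conditions $H^TX=0$ and $HZ=0$ are $Nn-(n-k)^2$ linear conditions on $H$. The pairs $(X,Z)$ form a manifold of dimension $(D+k)(n-k)$, and the difference of these two numbers is $kD$. The maps $R$ and $L$ are given by two separate components of the third derivative on $X \oplus Z$. They consist of $k$ quadratic forms on $X$ and $D$ quadratic forms on $Z$. So if the second and third derivatives can be prescribed independently, the existence of a frame with invariants $(k,e_L,e_R)$ at a given point has codimension at least
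\begin{equation}
\Gamma := kD + c(e_R;D,k) + c(e_L;k,D). \label{codim}
\end{equation}
For forms, Euler's identity is an obstacle to this independence, and it has to be dealt with separately.

\begin{proposition}\label{generic}
There is a dense open set of forms $P$ of degree $m \geq 3$ for which the following holds at all points $p \neq 0$. Frames of order at least $2$ have index at most $n-1$. Frames of order $1$ have index at most $n$, or at most $3$ if $N=n=2$.
\end{proposition}
\begin{proof}
By homogeneity it suffices to consider $|p|=1$. A limit of frames of order $k$ is a frame of order $k$, and the index cannot drop in the limit. So the stated property is open. For density, it will be shown that the forms which fail it lie in a semialgebraic set of lower dimension.

Let $\Pi$ be a hyperplane through the origin which does not contain $p$. Choose coordinates $(u,y)$ with $p=(1,0)$ and $\Pi=\{u=0\}$, and write $P = \sum_j u^{m-j}P_j(y)$. The full Hessian $\nabla^2P(p)$ corresponds bijectively to $(P_0,P_1,P_2)$, and $\nabla^3P(p)|_\Pi$ corresponds to $P_3$. Hence these two derivatives can be prescribed independently.

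First consider frames with $p \notin X \oplus Z$, and choose $\Pi \supset X \oplus Z$. The incidence set of all $(P,p,X,Z,\ker R,\ker L)$ with given invariants then has dimension at most that of the space of forms plus $N+n-1-\Gamma$. After its projection is discarded whenever this number is negative, all such frames satisfy
\begin{equation}
\Gamma \leq 2n+g-1. \label{count}
\end{equation}
If $k \geq 2$, then \eqref{cbound} and \eqref{count} give $k^2+3(e_L+e_R) \leq 2n-1$. Hence $2(k+e_L+e_R)<2n$, as required. If $k=1$, then $e_L \leq 1$, and \eqref{count} reads
\[ (g+1)e_L+\tfrac12e_R(e_R+1) \leq 2n-2. \]
When $g \geq 1$, the left-hand side is at least $2(e_L+e_R)-1$, so $e_L+e_R \leq n-1$. When $g=0$, one has $e_R \leq 1$ as well, so the index is at most $3$. It equals $1$ if $n=1$.

Next consider frames with $p=(x,z) \in X \oplus Z$. The point $p$ now varies in a sphere of dimension $D+k-1$. The dimension of the set of all $(P,p,X,Z)$ therefore exceeds that of the space of forms by
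\[ D+k-1-kD = -(k-1)(D-1). \]
Generically, then, $k=1$, and any further condition of positive codimension can be excluded. In particular one may assume that $x \neq 0$ and $z \neq 0$, so that $z$ spans $Z$.

Let $b(w,w') := \partial_w\partial_{w'}\partial_zP(p)$ for $w,w' \in X$, where $\partial_z$ here means differentiation along the vector $(0,z)$. Since $(0,z)=p-(x,0)$, Euler's identity gives
\[ b(w,w') = (m-2)\,\partial_w\partial_{w'}P(p) - \nabla^3P(p)[w,w',(x,0)]. \]
Choose $\Pi \supset X$ with $p \notin \Pi$. Varying the $xx$-block of $\nabla^2P(p)$, while $H(p)$ and $\nabla^3P(p)|_\Pi$ are held fixed, makes $b$ an arbitrary symmetric form. So degenerate $b$ can be excluded, and $e_R=0$. Euler's identity also gives
\[ L(z)(w,z) = (m-2)\,w \cdot H(p)z - b(x,w) = -b(x,w). \]
This is nonzero for some $w$, so $e_L=0$. The index is therefore $1$.
\end{proof}

Let $U$ be the set of forms which satisfy proposition \ref{generic} and the following two conditions:
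\begin{enumerate}
\item[(i)] $P_x(0,z) \neq 0$ for all nonzero $z \in \C^n$.
\item[(ii)] $P_{xz}(x,0)$ has rank $n$ at every nonzero $x \in \C^N$ with $P_z(x,0)=0$.
\end{enumerate}
The components of $P_x(0,z)$ are $N \geq n$ arbitrary forms of degree $m-1$ in $z$, and those of $P_z(x,0)$ are $n$ arbitrary forms of degree $m-1$ in $x$. So (i) and (ii) are nonempty Zariski open conditions, the second by Bertini's theorem. Thus $U$ is open and dense.

Let $P$ and $S$ be as in theorem \ref{homthm}. Put $\Omega := \{\frac14 \leq |p| \leq 4\}$ and $S_\tau(p) := \tau^{-m}S(\tau p)$. This family extends smoothly to $\tau=0$, with $S_0=P$. By compactness, the bounds of proposition \ref{generic} hold for $S_\tau$ on $\Omega$ when $\tau$ is small.

\begin{proposition}\label{type}
For small $\tau$, the phases $S_\tau$ have finite type on $\Omega$, uniformly in $\tau$.
\end{proposition}
\begin{proof}
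The Malgrange preparation theorem \cite[Chapter IV]{gg} states the following. If a finitely generated module over the smooth germs in $(x,y)$ becomes finite-dimensional modulo the germs in $y$ which vanish at the base point, then it is finitely generated over the smooth germs in $y$.

Take $y=(z,\zeta,\tau)$, and let $I$ be the ideal generated by the components of $\nabla_zS_\tau-\zeta$ and the $n \times n$ minors of the mixed Hessian of $S_\tau$. At $y=(z_0,\zeta_0,0)$ the generators are polynomials in $x$. By (ii), their leading forms have no common nonzero complex zero. So they generate an ideal of finite codimension among polynomials in $x$, and hence also among smooth germs at any point $x_0$.

The preparation theorem therefore applies to the quotient by $I$ at $(x_0,z_0,\zeta_0,0)$. By the Cayley--Hamilton theorem, near this point $I$ contains, for each $i$, a monic polynomial in $x_i$ whose coefficients are smooth functions of $y$. On the set \eqref{finitetype} the generators of $I$ are $O(\beta)$, and so are these polynomials. If their degrees are at most $\nu$, each $x_i$ is confined to boundedly many intervals of length $O(\beta^{1/\nu})$.

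Only bounded $\zeta$ are relevant, so finitely many such neighborhoods suffice for all small $\tau$. With $x$ and $z$ exchanged, the same argument applies using (i).
\end{proof}

Proposition \ref{main} now gives a bound $O(\lambda^{-\delta})$ for the phases $S_\tau$, with amplitudes supported in $\{\frac12 \leq |p| \leq 2\}$. The bound is uniform for small $\tau$, and the exponent is as follows.
\begin{enumerate}
\item If $n \geq 2$ and $(N,n) \neq (2,2)$, then \eqref{local} holds with some $E'<n$. For $g \geq n$ this gives $\delta=\frac n2$. For $g<n$ it gives some $\delta>\frac n2-\frac{n-g}6 = \frac{N+n}6 \geq \frac{N+n}{2m}$.
\item If $N=n=2$ and $m \geq 4$, then \eqref{local} holds with some $E'<3$, so one can take $\delta>\frac12 \geq \frac{N+n}{2m}$.
\item If $n=1$, then $E=1$. For $N \geq 3$ this gives $\delta=\frac12$. For $N=2$ and $N=1$ it gives any $\delta<\frac12$ and any $\delta<\frac13$ respectively. Since $m \geq 4$ in these two cases, one can take $\delta>\frac{N+1}{2m}$.
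\end{enumerate}
So in every case either $\delta=\frac n2$, or $\frac{N+n}{2m}<\delta<\frac n2$.

Decompose $a$ smoothly into a piece supported where $|p| \lesssim \lambda^{-1/m}$ and pieces $a(p)\psi(p/\tau)$. Here $\tau \geq \lambda^{-1/m}$ is dyadic and $\psi$ is supported in $\{\frac12 \leq |p| \leq 2\}$. The first piece has Hilbert--Schmidt norm $O(\lambda^{-(N+n)/2m})$. If $a$ has small support, only small $\tau$ occur. If $S=P$, then $S_\tau=P$ for all $\tau$ and no restriction is needed. After rescaling, the piece at scale $\tau$ has norm
\[ O\big(\tau^{\frac{N+n}2}(\lambda\tau^m)^{-\delta}\big). \]
If $2m\delta>N+n$, the sum over $\tau$ is dominated by its smallest scale and is $O(\lambda^{-(N+n)/2m})$. If $\delta=\frac n2$ and $mn<N+n$, the sum is $O(\lambda^{-n/2})$.

If $\delta=\frac n2$ and $mn=N+n$, there are $O(\log\lambda)$ pieces, each of norm $O(\lambda^{-n/2})$. Split $\psi$ into a part supported where $|x| \geq \frac18$ and a part supported where $|z| \geq \frac18$. The operators of the first kind have boundedly overlapping supports in $x$, and those of the second kind have boundedly overlapping supports in $z$. In both cases the squares of the norms add, up to a constant. This gives $O(\lambda^{-n/2}(\log\lambda)^{1/2})$ and completes the proof of the upper bounds.

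The lower bounds come from the usual test. Suppose that $A \times B$ lies in a small neighborhood of a point where $a \neq 0$, and that $\lambda|S(x,z)-u(x)-v(z)| \leq \frac1{10}$ on $A \times B$ for some real functions $u$ and $v$. Applying $T_\lambda$ to $e^{-i\lambda v}1_B$ shows that
\begin{equation}
\|T_\lambda\| \gtrsim (|A||B|)^{\frac12}. \label{knapp}
\end{equation}
Below, $c$ is a small constant. Balls of radius $c\lambda^{-1/m}$ about the origin give $\lambda^{-(N+n)/2m}$. Balls of radii $c$ and $c\lambda^{-1}$, with $u(x)=S(x,0)$, give $\lambda^{-n/2}$.

Finally, suppose that $N=(m-1)n$ and that $P_z(x_0,0)=0$ for some real $x_0 \neq 0$. Take
\[ A := \{|x| \leq c,\ |S_z(x,0)| \leq \lambda^{-\frac12}\}, \qquad B := \{|z| \leq c\lambda^{-\frac12}\}, \qquad u(x) := S(x,0). \]
By (ii), for small $\tau$ the map $x \mapsto \nabla_zS_\tau(x,0)$ is a submersion with a zero near $x_0$. So for each small dyadic $\tau$ with $\tau^{m-1} \geq \lambda^{-1/2}$, the part of $A$ where $|x|$ is comparable to $\tau$ has measure at least a constant times
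\[ \tau^N(\lambda^{-\frac12}\tau^{1-m})^n = \lambda^{-\frac n2}. \]
Hence $|A| \gtrsim \lambda^{-n/2}\log\lambda$, and \eqref{knapp} gives $\|T_\lambda\| \gtrsim \lambda^{-n/2}(\log\lambda)^{1/2}$. Such a point $x_0$ exists for every form sufficiently near $x_N^{m-2}\sum_{i \leq n}x_iz_i$, by the implicit function theorem at the last coordinate vector. \qed

\section{Proof of theorem 2}
\label{smoothsec}
Here $g=0$ and $D=k$, and the second and third derivatives of a smooth phase are unconstrained. Write $e := e_L+e_R$, so that $e \leq 2k$. By \eqref{cbound} and \eqref{codim},
\[ \Gamma \geq k^2+\tfrac12k(k+1)e. \]

Suppose that $\Gamma \leq 2n$. If $k \geq 7$, then $\frac12k(k+1) \geq 4k \geq 2k+e$. Hence $(k+e)^2 \leq \Gamma \leq 2n$, and $k+e \leq \kappa$. If $k \leq 6$, then $k+e \leq 18 \leq \kappa$, because $2n \geq 324$.

It follows that the $3$-jets which admit a frame of index greater than $\kappa$ form a closed semialgebraic set of codimension greater than $2n$. Such a set is a finite union of submanifolds of codimension greater than $\dim\Omega$. By the Thom transversality theorem \cite[Chapter II]{gg}, the phases whose jets avoid it at every point of $\Omega$ are dense. They form an open set because $\Omega$ is compact. Proposition \ref{main} with $E=\kappa$ now gives the upper bound.

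For the lower bound, suppose that $H$ has corank $\kappa$ at a point where $a \neq 0$. Translate this point to the origin, and split $x=(x',x'')$ and $z=(z',z'')$ with $x'',z'' \in \R^\kappa$. After linear changes in $x$ and in $z$,
\[ S(x,z)-S(x,0)-S(0,z)+S(0,0) = x' \cdot z'+O(|p|^3). \]
Let $A$ and $B$ be boxes of side $c\lambda^{-1/2}$ in the primed variables and $c\lambda^{-1/3}$ in the others. Then \eqref{knapp} gives
\[ \|T_\lambda\| \gtrsim \lambda^{-\frac{n-\kappa}2-\frac\kappa3} = \lambda^{-\frac n2+\frac\kappa6}. \]

It remains to show that such a point exists for an open set of phases. Assume that $a(0) \neq 0$, put $y := (x',z') \in \R^{2(n-\kappa)}$, and consider
\[ S := x' \cdot z'+\frac12\sum_{i=1}^\kappa\big((x_i'')^2z_i''+x_{i+1}''(z_i'')^2\big)+\sum_l y_l\,(x'' \cdot C_lz''), \]
where the indices $i$ are taken modulo $\kappa$ and the $C_l$ are $\kappa \times \kappa$ matrices. The block $S_{x''z''}$ is linear in $p$. The variables $x''$ and $z''$ appear in $2\kappa$ distinct entries of it. Since $2(n-\kappa) \geq \kappa^2-2\kappa$, the $C_l$ can be chosen to span the remaining entries.

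The Schur complement of $S_{x'z'}$ in $H$ agrees with this block up to $O(|p|^2)$. It is therefore a submersion at the origin onto the $\kappa \times \kappa$ matrices, and it vanishes there. By the implicit function theorem, the Schur complement of every nearby phase vanishes at some point near the origin. At that point $H$ has corank $\kappa$. \qed

\end{document}
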